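\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\eps}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\nn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}

\title[Energy inequalities for detached shocks]{Energy inequalities for the detached shock in front of a blunt body}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Energy inequalities are proven for the elliptic-hyperbolic operator which governs a thin shock layer. They imply that steady potential flow at large Mach number past a prescribed convex blunted wedge or cone has a global solution with a detached shock. The gas is subsonic at the nose and, unless the body is too wide, accelerates smoothly through a sonic surface. The dimension is arbitrary, and the nose need not be symmetric or small. The distance from the nose to the shock is found to leading order, and the weak shock is recovered at infinity. A corresponding result holds on the windward side of a bounded convex body. \textit{MSC2020}: 35M10, 35R35, 76H05, 76K05, 76L05.
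\end{abstract}
\maketitle

\section{Introduction}

The equations
\begin{equation}\label{pot}
\dv(\rho\nabla\phi)=0,\qquad
\rho^{\gamma-1}=c^2=\delta+\frac{\gamma-1}{2}\left(1-|\nabla\phi|^2\right)
\end{equation}
describe steady potential flow of a polytropic gas in $\mathbb R^{m+1}$, $m\ge1$. Here $\phi$ is the velocity potential, $\rho$ the density, $c$ the speed of sound, and $\gamma>1$ a constant. Units are chosen so that the oncoming stream has potential $e\cdot x$, where $e$ is a unit vector. If $\eps$ is the density of that stream and $M_\infty$ its Mach number, then
\[
\delta=\eps^{\gamma-1}=M_\infty^{-2}.
\]
Eq.\ (\ref{pot}) is elliptic where $|\nabla\phi|<c$ and hyperbolic where $|\nabla\phi|>c$.

When a supersonic stream meets a body with a rounded nose, a shock stands some distance ahead of it \cite{CF}, \cite{HP}. The gas behind the shock comes to rest at the nose and regains supersonic speed farther along. The \emph{blunt body problem} is to construct this flow when the body is given. Precisely, we seek a Lipschitz function $\phi$ outside the body which equals $e\cdot x$ ahead of a hypersurface disjoint from the body, is $C^2$ in the closed layer between the two, and satisfies
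\begin{equation}\label{weak}
\int\rho\nabla\phi\cdot\nabla v\,dx=0\qquad\forall\,v\in C^1_c(\mathbb R^{m+1}),
\end{equation}
the integral being taken outside the body. This identity contains the slip and Rankine--Hugoniot conditions. The entropy condition requires that the gas be compressed as it crosses the shock. The shock is a free boundary, and the equation changes type along a second unknown surface which meets it. For background on such problems see \cite{CFe}.

The existence theorems known to us for a prescribed blunt body are two-dimensional and symmetric, and concern flows which stay subsonic behind the shock. Bae and Xiang \cite{BX} treat blunted wedges at large Mach number, with the strong oblique shock at infinity. Elling \cite{E} has recently obtained bow shocks of weak type for some convex wedges and some Mach numbers. For sharp bodies at large Mach number, where the shock is attached, see \cite{HQ}, \cite{LWY}, and the approximate solutions of \cite{H}. The last of these papers discusses the obstacle which the sonic transition presents in the blunt case.

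We solve the blunt body problem for eq.\ (\ref{pot}), sonic transition included, for every body satisfying hypotheses (B1) and (B2) below and every sufficiently large Mach number (Corollary 7). The solution is global, and the result holds in every dimension, in particular for three-dimensional noses without symmetry. For a bounded body of positive curvature, such as a sphere or an ellipsoid at incidence, we construct the flow over any compact part of the windward side (Corollary 8).

The method is the one which Otway \cite{O} applied to the cold plasma model and to equations of Keldysh type, following Friedrichs \cite{F}, Didenko \cite{D}, and Lupo, Morawetz, and Payne \cite{LMP}. One finds a first-order multiplier whose product with the operator is positive on both sides of the sonic set, and deduces existence by duality. In \cite{O} the coefficients of the multiplier are defined separately on the two sides, so that the type-change function $K$ enters the energy as $|K|$. Here the multiplier is built on the tangential part of the oncoming velocity, and its zeroth-order coefficient is tuned to the critical speed, so that $K$ enters as $K^2$. The acceleration of the gas supplies positivity where $K=0$. The shock condition supplies a positive boundary term, which dominates the lower-order terms because the layer is thin.

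Several other ideas are borrowed. Expansions in the thickness of the layer are classical \cite{Ch}, \cite{HP}. The favorable effect of acceleration on equations of Keldysh type is known from nozzle flow \cite{K}; see \cite{WY} for an account of recent work. Weighted multipliers for supersonic conical shocks appear in \cite{LWY}. We fix the shock by a partial hodograph transformation, \emph{cf.}\ \cite{MT}, and linearize in the good unknown of Alinhac \cite{A}.

In Sec.\ 2 we construct approximate solutions and linearize about them. The linear inequalities are proven in Sec.\ 3 and the nonlinear one in Sec.\ 4. As in \cite{O}, the inequalities are the theorems and the existence results are their corollaries. Symbol computations are collected in the Appendix.

Throughout, $x=(x',e\cdot x)$, the body is the set $e\cdot x\ge B(x')$, and $\kappa_*=\sqrt{(\gamma-1)/2}$. We assume:

\medskip

(B1) $B\in C^\infty(\mathbb R^m)$ is convex, and $B=\kappa|x'|$ for large $|x'|$, where $\kappa>0$ and $\kappa\ne\kappa_*$.

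\medskip

(B2) The Hessian of $B$ is positive-definite at the points where $\nabla B=0$ or $|\nabla B|=\kappa_*$.

\medskip

\noindent Constants $C$ are positive and independent of $\eps$, and $o(1)$ refers to $\eps\to0$.

\section{Equations for the shock layer}

Let $\Sigma$ be the surface of the body, with induced metric $g$, area element $dy$, and divergence $\dv$. Let $N$ be the unit normal pointing into the gas and $S=dN\ge0$ the shape operator. Let $z$ be the restriction of $e\cdot x$ to $\Sigma$, let $V$ be its gradient, and put
\[
\sigma=-e\cdot N,\qquad q=|V|=\sqrt{1-\sigma^2}.
\]
The Hessian of $z$ is $\sigma S$. Convexity gives $|\nabla B|\le\kappa$ and $B\ge\kappa|x'|$. Since $B$ is smooth, both $\sigma$ and $z$ have positive lower bounds. The only critical point of $z$ is its minimum $y_0$, the \emph{nose}. We call the conical part of $\Sigma$ the \emph{end}.

In the limit $\eps\to0$ the velocity in the layer will be $V$. Accordingly we define
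\[
\rho_\delta=\Big(\delta+\frac{\gamma-1}2\sigma^2\Big)^{1/(\gamma-1)},\qquad c_0^2=\frac{\gamma-1}2\sigma^2,\qquad q_*^2=\frac{\gamma-1}{\gamma+1},
\]
and the type-change function
\begin{equation}\label{K}
K=1-\frac{q^2}{c_0^2}=\frac{\gamma+1}{2c_0^2}\left(q_*^2-q^2\right).
\end{equation}
It vanishes exactly where $|\nabla B|=\kappa_*$, and is a nonzero constant on the end.

Put $\tau=\log z$, $T=zV$, and $\hat g=z^{-2}g$. Then $T$ is the $\hat g$-gradient of $\tau$ and has $\hat g$-length $q$. On the end $\hat g$ is a product metric and $T=q^2\partial_\tau$. Lengths of covectors, covariant derivatives, and Hessians on $\Sigma$ will henceforth refer to $\hat g$, while $\dv$ and $dy$ keep their meaning. Because $T(q^2)=2z\sigma\,g(SV,V)$, hypothesis (B2) gives
\begin{equation}\label{acc}
TK<0\ \text{ where }K=0,\qquad \Hess\tau>0\ \text{ at }y_0.
\end{equation}

Let $\Omega=\Sigma\times[0,1]$, with coordinates $(y,\eta)$, and let $\Gamma=\{\eta=1\}$. We write $d$ for the differential in $y$, and $C_b^l$ for the functions or tensors whose derivatives of order at most $l$ are bounded. Let $\mathcal A$ be the space of functions $f\in C_b^\infty(\Omega)$ for which there is a smooth $f^\infty(\eta)$ with $f-f^\infty\in z^{-1/2}C_b^\infty$.

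The exterior of the body is parametrized by $x=y+rN(y)$, $r\ge0$. In these coordinates $dx=\omega\,dy\,dr$ with $\omega=\det(1+rS)$, and $e\cdot x=z-\sigma r$. We describe the layer and the potential by one unknown $h(y,\eta)>0$, setting
\begin{equation}\label{hod}
r=\eps\eta zh,\qquad \phi=z(1-\eps\sigma h),\qquad p=\eps^{-1}h_\eta .
\end{equation}
Then $\eta=0$ is the body, $\Gamma$ is the shock, and $\phi=e\cdot x$ on $\Gamma$ automatically. Also $\phi_r=-\eps\sigma p/(h+\eps\eta p)$.

Write $j=\rho\nabla\phi-\eps e=j'+j^r\partial_r$, with $j'$ tangent to $\Sigma$, and put
\[
\mathcal F=\eps^{-1}\omega\,r_\eta\,j',\qquad \mathcal E=\eps^{-1}\omega\,(j^r-j'\cdot dr).
\]
These are smooth functions of $(y,\eta,h,dh,p,\eps,\delta)$ up to $\eps=\delta=0$. On the end they are invariant under translations of $\tau$. At $\eps=0$,
\begin{equation}\label{lead}
\mathcal F=\rho_\delta hT,\qquad \mathcal E=\sigma-\rho_\delta\sigma p/h-\rho_\delta\,\eta\,(Th+q^2h).
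\end{equation}
On $\eta=0$ we have exactly $\mathcal E=\sigma-\rho\sigma p/h$. The left side of (\ref{weak}) equals $\eps\mathcal W(h;v)$, where
\begin{equation}\label{W}
\mathcal W(h;v)=\frac1\eps\int_{\rm layer}j\cdot\nabla v\,dx+\int_\Sigma\sigma v\,dy
=\int_\Omega(\mathcal F\cdot dv+\mathcal Ev_\eta)\,dy\,d\eta+\int_{\eta=0}\sigma v\,dy.
\end{equation}
So we have to solve
\begin{equation}\label{layer}
\mathcal N(h)\equiv\dv\mathcal F+\partial_\eta\mathcal E=0\ \text{ in }\Omega,\qquad h_\eta=0\ \text{ on }\eta=0,\qquad \mathcal E=0\ \text{ on }\Gamma.
\end{equation}

\subsection{Approximate solutions}

In this subsection $\eps$ and $\delta$ are independent small parameters.

\bigskip

\textbf{Lemma 1}. \emph{If $f\in\mathcal A$ is independent of $\eta$, then the equation $\dv(\rho_\delta vT)=f$ has a solution $v\in\mathcal A$, independent of $\eta$, which depends linearly and continuously on $f$ and smoothly on $\delta$. If $f$ has a positive lower bound, then so has $v$.}

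\bigskip

\emph{Proof}. The equation is $Tv+\chi v=f/\rho_\delta$, where $\chi=\rho_\delta^{-1}\dv(\rho_\delta T)$. We have $\chi=z\tr S>0$ at the nose and $\chi=mq^2$ on the end. Let $\varphi_t$ be the flow of $T$ and put
\[
v(y)=\int_0^\infty\exp\Big(-\int_0^t\chi(\varphi_{-s}y)\,ds\Big)\,(f/\rho_\delta)(\varphi_{-t}y)\,dt.
\]
Every backward orbit tends to $y_0$. By (\ref{acc}) the backward flow is a contraction near $y_0$, so its derivatives of each order are bounded for $t\ge0$, locally uniformly in $y$. Hence the integrand and all its derivatives decay exponentially in $t$, and $v$ is a smooth solution, positive if $f$ is. On the end the equation is $q^2(\partial_\tau+m)v=f/\rho_\delta$. Integrating from a fixed cross-section and using $m>1/2$, we obtain $v\in\mathcal A$ with $v^\infty=f^\infty/(mq^2\rho_\delta)$. This proves the lemma.

\bigskip

Let $h_0>0$ be the solution given by Lemma 1 of
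\begin{equation}\label{h0}
\dv(\rho_0h_0T)=\sigma.
\end{equation}

\textbf{Proposition 2}. \emph{On the end, (\ref{layer}) has an exact solution $h^c(\eta)=h_0^\infty+O(\eps+\delta)$. For every $n\ge1$ there is an $h^a\in\mathcal A$, with limit $h^c$ at infinity and with $h^a_\eta=0$ on $\eta=0$, such that}
\[
h^a-h_0=O(\eps+\delta),\quad h^a_\eta=O(\eps)\quad\text{\emph{in }}C_b^\infty,
\]
\[
\mathcal N(h^a)=O(\eps^{n+1}),\quad \mathcal E(h^a)|_\Gamma=O(\eps^{n+1})\quad\text{\emph{in }}z^{-1/2}C_b^\infty.
\]

\emph{Proof}. Substitute formal series $h=\sum\eps^ih^{(i)}$ and $p=\sum\eps^ip^{(i)}$, where $h^{(0)}_\eta=0$ and $h^{(i+1)}_\eta=p^{(i)}$. Let $\mathcal F_i$ and $\mathcal E_i$ be the coefficients of $\eps^i$ in $\mathcal F$ and $\mathcal E$. Put $\sigma_0=\sigma$ and $\sigma_i=0$ for $i>0$. Then (\ref{layer}) becomes
\begin{equation}\label{rec}
\dv\int_0^1\mathcal F_i\,d\eta=\sigma_i,\qquad \mathcal E_i=\sigma_i-\int_0^\eta\dv\mathcal F_i\,d\eta'.
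\end{equation}
Suppose that the terms $h^{(i')},p^{(i')}$ with $i'<i$ are known. Then $h^{(i)}_\eta$ is known, and by (\ref{lead}) $\mathcal F_i$ equals $\rho_\delta h^{(i)}T$ plus known terms. Lemma 1 and the first equation in (\ref{rec}) determine the mean of $h^{(i)}$ over $\eta$, and hence $h^{(i)}$. Now $\mathcal E_i$ equals $-\rho_\delta\sigma p^{(i)}/h^{(0)}$ plus known terms, so the second equation determines $p^{(i)}$. All these functions lie in $\mathcal A$, and $p^{(i)}=0$ on $\eta=0$.

On the end, if $h$ depends only on $\eta$, then $\mathcal F=fT$, where $f$ and $\mathcal E$ are functions of $(\eta,h,p,\eps,\delta)$. The problem reduces to
\[
h_\eta=\eps p,\qquad \partial_\eta\mathcal E=-mq^2f,\qquad \mathcal E(0)=\sigma,\qquad\mathcal E(1)=0.
\]
By (\ref{lead}) we can express $p$ in terms of $\mathcal E$ and $h$. Solve the resulting initial-value problem with $h(0)=t$. For $\eps=0$ we get $\mathcal E(1)=\sigma-mq^2\rho_\delta t$, which has a simple zero in $t$. The Implicit Function Theorem yields $h^c$, smooth in $(\eps,\delta)$. Its Taylor coefficients in $\eps$ satisfy (\ref{rec}) on the end, and so do the limits $h^{(i),\infty}$. They coincide, since (\ref{rec}) has only one solution depending on $\eta$ alone. Put
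\[
h^a=h^c+\sum_{i=0}^{n+1}\eps^i\left(h^{(i)}-h^{(i),\infty}\right).
\]
The two residuals are smooth functions of $\eps$ with values in $\mathcal A$. Their limits at infinity vanish because $h^c$ is exact, and their Taylor coefficients vanish up to order $n$ by (\ref{rec}). This completes the proof.

\subsection{The linearized problem}

From now on $\delta=\eps^{\gamma-1}$. A variation $\dot h$ changes $r$ by $\dot r=\eps\eta z\dot h$. At a fixed point of space it changes $\phi$ by $-\eps\psi$, where
\[
\psi=z(\sigma+\eta\phi_r)\dot h.
\]
Put $A=I-c^{-2}\nabla\phi\otimes\nabla\phi$. We claim that the derivative of $\mathcal W$, with $v$ fixed as a function on $\Omega$, is given by
\begin{equation}\label{lin}
-\mathcal W'=\int_{\rm layer}\rho A\nabla\psi\cdot\nabla v\,dx+\int_\Gamma\dv\Big(\frac{\omega j'\psi}{\sigma+\phi_r}\Big)v\,dy-\int_\Omega\mathcal N(h)\,\dot r\,v_r\,dy\,d\eta.
\end{equation}
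To see this, differentiate (\ref{W}) with $v$ fixed as a function of $x$ instead. The result is
\[
\mathcal W'+\mathcal W(h;\dot rv_r)=-\int_{\rm layer}\rho A\nabla\psi\cdot\nabla v\,dx+\int_\Gamma z\dot h\,(\omega j'\cdot dv+\eps\mathcal Ev_r)\,dy.
\]
Since $\dot r=0$ on the body,
\[
\mathcal W(h;\dot rv_r)=-\int_\Omega\mathcal N\dot rv_r\,dy\,d\eta+\int_\Gamma\mathcal E\dot rv_r\,dy.
\]
The terms in $\mathcal E$ cancel, and (\ref{lin}) follows.

We evaluate (\ref{lin}) at $h^a$ and introduce a weight. Let $\lambda(\tau)$ be a smooth nonincreasing function, equal to a constant $\Lambda\ge1$ for $\tau\le R$ and to $3/4$ for $\tau\ge R+1$. The numbers $R$ and $\Lambda$ will be chosen in Theorem 3. Let $\Theta(\tau)$ be a primitive of $\lambda$ and put
\[
\ell=2\lambda+m-1,\qquad d\mu=\rho_0\sigma^{-1}z^{-m}dy.
\]
The measure $\mu$ is comparable to the volume of $\hat g$. Integrals written without a measure are taken with respect to $d\mu$ or $d\mu\,d\eta$.

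In (\ref{lin}) put $\psi=e^\Theta u$, replace $v$ by $e^{-\Theta}z^{1-m}v$, and divide by $\eps$. Call the result $\mathcal B(u,v)$. Write
\[
u'=\eps^{-1}u_\eta,\qquad \mathbf u=(u,du,u'),
\]
and define
\[
w=\sigma h_0,\qquad \alpha=\sigma/h_0,\qquad G(\xi)=w\left(|\xi|^2-c_0^{-2}(T\xi)^2\right),
\]
where $T\xi$ is the value of the covector $\xi$ on $T$. We use the same letter $G$ for the associated bilinear form.

By Proposition 2, the first term of (\ref{lin}) contributes the integrand
\[
G\big(du+\lambda u\,d\tau,\ dv-(\lambda+m-1)v\,d\tau\big)+\alpha u'v',
\]
up to a bilinear form in $(\mathbf u,\mathbf v)$ with coefficients $o(1)$. The last term of (\ref{lin}) is also such an error. Since $G(d\tau,\xi)=wKT\xi$, an integration by parts on $\Sigma$ produces the operator
\begin{equation}\label{P}
Pu=-\dv_\mu(G\,du)-\ell wK\,Tu+b_0u,\qquad b_0\in C_b^\infty.
\end{equation}
In the boundary term, $\omega j'/(\sigma+\phi_r)$ tends to $\rho_0V/\sigma$. Put
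\[
\beta=z\sigma\rho_0^{-1}\dv(\rho_0V/\sigma).
\]
Then $\dv_\mu T=\beta+(1-m)q^2$, and the limiting boundary operator is $T+\lambda q^2+\beta=X+b$, where
\[
X=T+\tfrac12\dv_\mu T,\qquad b=\tfrac12(\beta+\ell q^2).
\]
The operator $X$ is skew-symmetric in $L^2(\mu)$. We have $\beta=z\tr S>0$ at the nose and $\beta=(m-1)q^2$ on the end. Altogether,
\begin{equation}\label{B}
\mathcal B(u,v)=\int_\Omega\left\{(Pu)v+\alpha u'v'+\mathcal H(\mathbf u,\mathbf v)\right\}+\frac1\eps\int_\Gamma(X_\eps u+b_\eps u)v.
\end{equation}
Here $X_\eps=T_\eps+\frac12\dv_\mu T_\eps$ for a vector field $T_\eps$ on $\Sigma$. The quantities $T_\eps-T$, $b_\eps-b$, and $\mathcal H$ tend to zero in $C_b^\infty$, and the part of $\mathcal H$ which pairs $(du,u')$ with $(dv,v')$ is symmetric.

On the body $\phi_r=0$ and $\dot r=0$, so the coefficient of $v'$ there is a positive multiple of $u'$. Thus if $u_\eta=0$ on $\eta=0$, then
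\[
\mathcal B(u,v)=\int_\Omega(Lu)v+\int_\Gamma(L_\Gamma u)v.
\]
The operators $L$ and $L_\Gamma$ are the linearizations of $\varpi\mathcal N$ and $-\varpi\mathcal E$, where $\varpi=\eps^{-1}\sigma\rho_0^{-1}ze^{-\Theta}$. With $i,j$ denoting tangential indices,
\begin{equation}\label{L}
\begin{split}
Lu&=-G_\eps^{\eta\eta}u_{\eta\eta}-2G_\eps^{i\eta}u_{i\eta}-G_\eps^{ij}u_{ij}+\text{lower order},\\
L_\Gamma u&=G_\eps^{\eta\eta}u_\eta+G_\eps^{i\eta}u_i+\eps^{-1}T_\eps u+O(\eps^{-1})u.
\end{split}
\end{equation}
In $C_b^\infty$ we have $\eps^2G_\eps^{\eta\eta}\to\alpha$, $\eps G_\eps^{i\eta}\to0$, and $G_\eps^{ij}\to G$. The lower-order coefficients of $L$ are $O(\eps^{-2})$.

\section{Inequalities leading to solutions of the linearized problem}

Let $\Delta$ be the Laplacian of $\hat g$ with respect to $\mu$. We give the Sobolev space $H^s=H^s(\Sigma)$ the norm $|v|_s=\|(1-\Delta)^{s/2}v\|_{L^2(\mu)}$. For a function on $\Omega$, $\|u\|_s$ is the norm in $L^2((0,1);H^s)$ and $|u|_s$ is the norm of the trace on $\Gamma$. Let $H^\infty=\bigcap_sH^s$ and $\mathcal D=\bigcap_sH^1((0,1);H^s)$.

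For an even integer $k\ge0$ and a small constant $\hbar>0$, define
\[
D=(1-\hbar^2\Delta)^{k/2},\qquad M=X_\eps+a,\qquad a=\ell q_*^2,
\]
\[
E_k(u)^2=\|u\|_{k+1}^2+\|u'\|_k^2+\eps^{-1}\left(|u|_k^2+|T_\eps u|_k^2\right).
\]
The differential operators $D$ and $M$ act only in $y$. The first is symmetric and maps $H^{s+k}$ isomorphically onto $H^s$.

\bigskip

\textbf{Theorem 3}. \emph{Given finitely many even integers $k\ge0$, we can choose $R$, $\Lambda$, and $\hbar$, independently of $n$, so that for each of these $k$ and all sufficiently small $\eps$,}
\begin{equation}\label{energy}
\mathcal B(u,DMDu)\ge C^{-1}E_k(u)^2\qquad\forall\,u\in\mathcal D,
\end{equation}
\begin{equation}\label{Mpos}
\int_\Sigma(DMv)(Dv)\ge C^{-1}|v|_k^2\qquad\forall\,v\in H^\infty.
\end{equation}

\bigskip

\emph{Proof}. We first replace $X_\eps,b_\eps,\mathcal H$ by $X,b,0$, and consider the terms of (\ref{B}) separately. Their symbols are computed in Proposition 9 of the Appendix. We show that each symbol has a uniform positive lower bound if first $R$ and then $\Lambda$ is taken large. In particular $R$ is so large that $\{\tau\ge R\}$ lies in the end.

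\medskip

\emph{The tangential term.} The form $\int(DPv)(MDv)$ has principal symbol $|\hbar\xi|^{2k}(\ell\,\Pi_1+\Pi_0)$, where
\[
\Pi_1=q_*^2G(\xi)-wK(T\xi)^2,\qquad
\Pi_0=-\tfrac12(\mathcal L_TG)(\xi)-k\{\log|\xi|,G\}\,T\xi.
\]
Split $\xi$ into components $\xi_\parallel$ along $d\tau$ and $\xi_\perp$ orthogonal to it; at the nose any splitting will do. Then $G=w(|\xi_\perp|^2+K\xi_\parallel^2)$, and (\ref{K}) gives
\begin{equation}\label{square}
\Pi_1=w\Big(q_*^2|\xi_\perp|^2+\frac{2c_0^2}{\gamma+1}K^2\xi_\parallel^2\Big).
\end{equation}
So $\Pi_1\ge0$, and for $\xi\neq0$ it vanishes only if $K=0$ and $\xi$ is a multiple of $d\tau$. At such a point $\partial_\xi G=0$ for $\xi=d\tau$, while $G(d\tau)=wKq^2$ everywhere. Therefore, at $\xi=d\tau$,
\[
\mathcal L_TG=wq^2\,TK,\qquad \{\log|\xi|,G\}=w\,TK,\qquad T\xi=q^2.
\]
By (\ref{acc}),
\[
\Pi_0=-\left(k+\tfrac12\right)wq^2\,TK>0.
\]

On the end $G/w$ is a constant linear combination of $|\xi|^2$ and $(T\xi)^2$, and $dw=O(z^{-1/2})$. Hence $\Pi_0=O(z^{-1/2})|\xi|^2$ there, whereas $\ell\ge3/2$ and $\Pi_1\ge C^{-1}|\xi|^2$. We fix $R$ so that $\ell\,\Pi_1+\Pi_0\ge C^{-1}|\xi|^2$ for $\tau\ge R$, whatever the value of $\Lambda$. The unit covectors over $\{\tau\le R\}$ form a compact set, on which $\Pi_0>0$ wherever $\Pi_1=0$. So the same bound holds there for large $\Lambda$.

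\medskip

\emph{The normal term.} The symbols of the remaining forms are functions of $\zeta=\hbar\xi$, and we omit the common factor $(1+|\zeta|^2)^k$. The form $\int D(\alpha v)(MDv)$ has symbol
\[
\ell q_*^2\alpha-\tfrac12T\alpha-k\frac{\langle\zeta,d\alpha\rangle\,T\zeta}{1+|\zeta|^2}.
\]
The last two terms are bounded independently of $\ell$ and are $O(z^{-1/2})$. The symbol is therefore uniformly positive if $R$, and then $\Lambda$, is large.

\medskip

\emph{The boundary term.} Put $U=Dv$ and $Zv=[D,X+b]v$. Since $X$ is skew-symmetric,
\begin{align*}
\int\big(D(X+b)v\big)(MU)&=\int(XU+bU+Zv)(XU+aU)\\
&\ge\tfrac12|XU|_0^2+\int\Big\{\big(ab-\tfrac12T(a+b)\big)U^2+aU\,Zv-\tfrac12(Zv)^2\Big\}.
\end{align*}
The last integral has symbol
\begin{equation}\label{bsym}
ab-\tfrac12T(a+b)+a\theta-\tfrac12\theta^2,\qquad \theta=k\frac{\Hess\tau(\zeta,\zeta)}{1+|\zeta|^2}.
\end{equation}
For $\tau\ge R$ we have $\theta=0$ and $\beta\ge0$. Also $T(a+b)\le0$ there, because $\ell$ is nonincreasing. So (\ref{bsym}) is at least $\frac12\ell^2q_*^2q^2$. For $\tau\le R$ the function $\ell$ is constant, and (\ref{bsym}) equals
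\[
\ell\left[\tfrac12q_*^2(\beta+\ell q^2)+q_*^2\theta-\tfrac14T(q^2)\right]-\tfrac14T\beta-\tfrac12\theta^2.
\]
Near the nose $\beta>0$, $\theta\ge0$, and $T(q^2)$ is small, so the bracket has a positive lower bound independent of $\ell$. Away from the nose the term $\ell q^2$ dominates. Thus (\ref{bsym}) is uniformly positive for large $\Lambda$. The form in (\ref{Mpos}) has symbol $a+\theta$, which is likewise positive for large $\Lambda$.

\medskip

Now fix $\Lambda$, and then fix $\hbar$ so small that the G\aa rding inequalities of the Appendix apply. We obtain
\begin{gather*}
\int(DPv)(MDv)\ge C^{-1}|v|_{k+1}^2-C|v|_k^2,\qquad \int D(\alpha v)(MDv)\ge C^{-1}|v|_k^2,\\
\int\big(D(X+b)v\big)(MDv)\ge\tfrac12|XDv|_0^2+C^{-1}|v|_k^2,
\end{gather*}
as well as (\ref{Mpos}).

We next restore $X_\eps$, $b_\eps$, and $\mathcal H$. The boundary computation holds with $X_\eps$ and $b_\eps$ throughout, and its last integral changes by $o(1)|v|_k^2$. So does the form in (\ref{Mpos}). By Proposition 9(a), the integral over $\Omega$ in $\mathcal B(u,DMDu)$ changes by $o(1)(\|u\|_{k+1}^2+\|u'\|_k^2)$. Apply the three inequalities to $u(\cdot,\eta)$, $u'(\cdot,\eta)$, and $u|_\Gamma$ respectively. This gives
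\[
\mathcal B(u,DMDu)\ge C^{-1}E_k(u)^2-C\|u\|_k^2.
\]
Finally,
\[
\|u\|_k^2\le2|u|_k^2+2\eps^2\|u'\|_k^2\le2\eps E_k(u)^2,
\]
so the error is absorbed for small $\eps$. This completes the proof of Theorem 3.

\bigskip

From now on we fix an even $k>m/2+3$ and make the choices of Theorem 3 for the orders $0$, $k$, and $k+2$. Let $\mathcal X_s$ be the Hilbert space of functions on $\Omega$ which satisfy $u_\eta=0$ on $\eta=0$ and have finite norm
\[
\nn{u}_s^2=\|u\|_{s+1}^2+\|u_\eta\|_s^2+\|u_{\eta\eta}\|_{s-1}^2+|u|_{s+1}^2+|u_\eta|_s^2.
\]
By smoothing in $y$, inequality (\ref{energy}) of order $s\in\{0,k\}$ extends to $u\in\mathcal X_{s+1}$. With $U=Du$ it then reads
\begin{equation}\label{strong}
E_s(u)^2\le C\Big(\int_\Omega(DLu)(MU)+\int_\Gamma(DL_\Gamma u)(MU)\Big).
\end{equation}

\bigskip

\textbf{Corollary 4}. \emph{For small $\eps$, and for every $f\in L^2((0,1);H^{k+2})$ and $f_\Gamma\in H^{k+2}$, the problem $Lu=f$, $L_\Gamma u=f_\Gamma$ has a unique solution $u\in\mathcal X_{k+1}$. The solution operator is bounded.}

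\bigskip

\emph{Proof}. Uniqueness follows from (\ref{strong}). For existence we use Lions' form of the Riesz Representation Theorem (\cite{L}, Ch.\ III). Let $\mathcal Y_0$ be a subspace of a Hilbert space $\mathcal Y$. Suppose that a bilinear form $\mathfrak b$ on $\mathcal Y\times\mathcal Y_0$ is continuous in its first argument, and that $\mathfrak b(v,v)\ge C^{-1}\|v\|^2$ on $\mathcal Y_0$. Then every bounded functional $F$ on $\mathcal Y_0$ equals $\mathfrak b(u,\cdot)$ for some $u\in\mathcal Y$ with $\|u\|\le C\|F\|$.

In this proof $D$ has order $k+2$. We first apply Lions' theorem to the form $\int(DMu)(Dv)$ on $H^{k+2}\times H^\infty$, using (\ref{Mpos}). Since $D^2H^\infty=H^\infty$, every element of $H^{k+2}$ equals $Mu$ for some $u\in H^{k+2}$. It follows that $MH^\infty$ is dense in $H^1$. Hence $DMD\,\mathcal D$ is dense in $H^1((0,1);H^{-k-1})$.

Next let $\mathcal Y$ be the space on which $E_{k+2}$ is finite, let $\mathcal Y_0=\mathcal D$, and take
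\[
\mathfrak b(u,v)=\mathcal B(u,DMDv),\qquad F(v)=\int_\Omega(Df)(MDv)+\int_\Gamma(Df_\Gamma)(MDv).
\]
The functional $F$ is bounded with respect to $E_{k+2}$. By (\ref{energy}) there is a $u\in\mathcal Y$ for which the identity
\[
\mathcal B(u,v)=\int_\Omega fv+\int_\Gamma f_\Gamma v
\]
holds for all $v\in DMD\,\mathcal D$. Both sides are continuous in $v\in H^1((0,1);H^{-k-1})$, so the identity holds on that whole space. Thus $Lu=f$, which shows that $u_{\eta\eta}\in L^2((0,1);H^{k+1})$. An integration by parts in $\eta$ gives both boundary conditions. The trace of $u_\eta$ lies in $H^{k+1}$, so $u\in\mathcal X_{k+1}$, with a bound in terms of the data. This completes the proof.

\bigskip

For the nonlinear problem we need all first derivatives of $Du$ on the shock. A second multiplier provides them.

\bigskip

\textbf{Theorem 5}. \emph{Let $s\in\{0,k\}$, let $D$ have order $s$, and let $\eps$ be small. If $u\in\mathcal X_{s+1}$, $f=Lu$, and $U=Du$, then $\nn{u}_s^2\le C\eps^{-2}I$, where}
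\[
I=\Big|\int_\Omega(Df)(MU)\Big|+\Big|\int_\Omega(Df)\,\eta U_\eta\Big|+\|f\|_{s-1}^2+|L_\Gamma u|_s^2.
\]

\bigskip

\emph{Proof}. Since $|MU|_0\le CE_s(u)$, inequality (\ref{strong}) gives $E_s(u)^2\le CI$. Solving $Lu=f$ for $u_{\eta\eta}$, we get $\|u_{\eta\eta}\|_{s-1}^2\le CI$. Consequently
\[
LU=Df+[L,D]u,\qquad \|[L,D]u\|_0\le C\eps^{-2}I^{1/2}.
\]
Multiply this equation by $\eta U_\eta$ and integrate by parts. There is no contribution from $\eta=0$, and the mixed derivatives contribute nothing on $\Gamma$. Thus
\[
\int_\Gamma\left(G_\eps^{ij}U_iU_j-G_\eps^{\eta\eta}U_\eta^2\right)\le C\eps^{-2}I.
\]
We have $G_\eps^{ij}\xi_i\xi_j\ge C^{-1}|\xi|^2-C(T_\eps\xi)^2$, and $|T_\eps u|_s$ is already controlled. Hence
\[
|u|_{s+1}^2\le C|u'|_s^2+C\eps^{-2}I.
\]
On the other hand, the formula for $L_\Gamma$ in (\ref{L}) gives
\[
|u'|_s\le o(1)|u|_{s+1}+CI^{1/2}.
\]
These two inequalities bound both traces, and the theorem follows.

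\section{Inequalities leading to detached shocks}

In this section $A_1\preceq A_2$ means that $A_1\le C\eps^{-C_0}A_2$ with an exponent $C_0$ \emph{independent of $n$}. The constant $C$ may depend on $n$. We take $n$ large and then $\eps$ small.

Let $\phi^a$ be the potential associated with $h^a$, and seek a solution of (\ref{layer}) in the form
\begin{equation}\label{ansatz}
h=h^a+\frac{e^\Theta u}{z(\sigma+\eta\phi^a_r)}.
\end{equation}
The factor multiplying $u$ is comparable to $z^{-1/4}$, and its $\eta$-derivative vanishes on $\eta=0$. The condition on the body is therefore $u_\eta=0$.

The operator $\mathcal N$ is quasilinear. With $a,b$ now denoting indices which run over all coordinates of $\Omega$, Taylor's formula gives
\[
\varpi\mathcal N(h)=\varpi\mathcal N(h^a)+Lu+\tilde H^{ab}u_{ab}+\tilde F.
\]
Here $\tilde H$ and $\tilde F$ are functions of $(y,\eta,\mathbf u)$ which vanish at $\mathbf u=0$ to first and second order respectively. We use (\ref{L}) to express the factor $u_{\eta\eta}$ in the third term through $Lu$ and the other derivatives, and divide by $1-\tilde H^{\eta\eta}/G_\eps^{\eta\eta}$. For small $|\mathbf u|$, problem (\ref{layer}) becomes
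\begin{equation}\label{nonlin}
Lu=Q(u)\equiv H^{ab}u_{ab}+F,\qquad L_\Gamma u=Q_\Gamma(u),\qquad u_\eta|_{\eta=0}=0.
\end{equation}
Since $\eps\varpi$ is comparable to $z^{1/4}$, we have
\begin{equation}\label{struct}
\begin{gathered}
H=z^{-1/4}F_1\cdot\mathbf u,\qquad F=F_0\mathcal R+z^{-1/4}F_2(\mathbf u,\mathbf u),\\
Q_\Gamma=\mathcal R_\Gamma+z^{-1/4}F_3(\mathbf u,\mathbf u).
\end{gathered}
\end{equation}
The $F_i$ are smooth functions of $(y,\eta,\mathbf u)$ whose derivatives of each order are $\preceq1$. By Proposition 2 the residuals $\mathcal R$ and $\mathcal R_\Gamma$ are $O(\eps^n)$ in $z^{-1/4}C_b^\infty$, and hence in every $H^s$. Moreover,
\begin{equation}\label{wall}
H^{\eta\eta}=0,\qquad H^{i\eta}=0\ \text{ on }\eta=0\ \text{ if }u_\eta=0\text{ there}.
\end{equation}
The first property holds by construction. For the second, (\ref{lin}) shows that the coefficients of the second derivatives in $\mathcal N(h)$ are proportional to the components of $A$ in the coordinates $(y,\eta)$. On the body the mixed components are multiples of $\phi_r$, which vanishes there for both $h$ and $h^a$.

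Let $\mathcal U$ be the ball $\nn{u}_k\le\eps^{n/2}$ in $\mathcal X_k$. On it,
\[
\sup_\eta\left(|u(\cdot,\eta)|_k+|u_\eta(\cdot,\eta)|_{k-1}\right)\le C\eps^{n/2}.
\]
Since $k>m/2+3$, $\mathbf u$ and its first two tangential derivatives are uniformly small. We apply Moser's product, composition, and commutator inequalities (\cite{T}, Ch.\ 13) on each slice $\eta=\rm const$. As no term of $Q$ contains $u_{\eta\eta}$, they give, for $u\in\mathcal U$ and $D$ of order $k$,
\begin{equation}\label{moser}
\|Q(u)\|_{k-1}+\sup_\eta|Q(u)(\cdot,\eta)|_{k-2}+\|DQ(u)-H^{ab}(Du)_{ab}\|_0+|Q_\Gamma(u)|_k\preceq\eps^n.
\end{equation}

The inverse of $L$ gains only one derivative, while $Q$ contains two. We therefore regularize with
\[
J=(1-\nu\Delta)^{-1},\qquad 0<\nu\le1.
\]
This operator is symmetric, commutes with $D$ and $\partial_\eta$, and maps $\mathcal U$ into itself.

\bigskip

\textbf{Theorem 6}. \emph{Let $0\le t\le1$, and let $u\in\mathcal U\cap\mathcal X_{k+1}$ satisfy}
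\begin{equation}\label{reg}
Lu=tJQ(Ju),\qquad L_\Gamma u=tJQ_\Gamma(Ju).
\end{equation}
\emph{Then $\nn{u}_k^2\preceq\eps^{3n/2}$, uniformly in $t$ and $\nu$.}

\bigskip

\emph{Proof}. We apply Theorem 5 with $s=k$. By (\ref{moser}), the last two terms of $I$ are $\preceq\eps^{2n}$. Put $\tilde u=Ju$, $U=Du$, and $W=JU$, and let $Y$ be either $M$ or $\eta\partial_\eta$. It remains to estimate
\begin{equation}\label{split}
\int_\Omega\big(DJQ(\tilde u)\big)(YU)=\int_\Omega\big(DQ(\tilde u)\big)(YW)+\int_\Omega\big(DQ(\tilde u)\big)[J,Y]U.
\end{equation}
The commutator is zero or equals $\nu J[\Delta,M]J$, which is bounded on $H^1$ uniformly in $\nu$. So the last integral is at most $C\|Q(\tilde u)\|_{k-1}\|u\|_{k+1}\preceq\eps^{3n/2}$. By (\ref{moser}), the first integral on the right equals
\begin{equation}\label{top}
\int_\Omega H^{ab}W_{ab}\,YW
\end{equation}
up to an error $\preceq\eps^{3n/2}$, where $H$ is evaluated at $\tilde u$.

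Solving (\ref{reg}) for $u_{\eta\eta}$ and using (\ref{moser}), we find that $\sup_\eta|u_{\eta\eta}(\cdot,\eta)|_{k-2}\preceq\eps^{n/2}$. The same holds for $\tilde u$, and therefore $\|H\|_{C_b^1(\Omega)}\preceq\eps^{n/2}$. Since $H^{\eta\eta}=0$, the contribution to (\ref{top}) of the zeroth-order part of $Y$ is estimated by one tangential integration by parts. For the vector field $Y^a\partial_a$ we use the identity
\[
2H^{ab}W_{ab}Y^cW_c=\nabla_a\left(2H^{ab}W_bY^cW_c-Y^aH^{bc}W_bW_c\right)+O\left(\|H\|_{C_b^1}|\nabla W|^2\right).
\]
The flux through $\eta=0$ vanishes, by (\ref{wall}) and because $Y^\eta=0$ there. The flux through $\Gamma$ is controlled by the traces included in $\nn{u}_k$. So (\ref{top}) is $\preceq\eps^{n/2}\nn{u}_k^2\le\eps^{3n/2}$. This completes the proof of Theorem 6.

\bigskip

\textbf{Corollary 7}. \emph{Let $m\ge1$, $\gamma>1$, and $l\ge2$, and let the body satisfy (B1) and (B2). There is an $M_0$ such that for every $M_\infty\ge M_0$ the blunt body problem for (\ref{pot}) has a solution on the whole exterior of the body. It has a single shock, which is detached and satisfies the entropy condition. The shock, and the potential in the closed layer, are of class $C^{l+1}$ and are given by (\ref{hod}). Moreover:}

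\medskip

\emph{i) In $C_b^l(\Omega)$ we have $h=h_0+O(\eps+\delta)$ and $\nabla\phi=V+O(\eps)$, with $h_0$ defined by (\ref{h0}). The distance from the nose to the shock, measured along the normal, is}
\[
\left(\frac{2}{(\gamma-1)M_\infty^2}\right)^{1/(\gamma-1)}\frac{1+o(1)}{\tr S(y_0)}.
\]

\emph{ii) If $\kappa>\kappa_*$, then the sonic points form a $C^l$ hypersurface, diffeomorphic to $\mathbb S^{m-1}\times[0,1]$, which joins the body to the shock. The flow is subsonic in the bounded part of the layer which it cuts off and supersonic in the rest. If $\kappa<\kappa_*$, then the flow is subsonic throughout the layer.}

\medskip

\emph{iii) At infinity $h-h^c$ and its derivatives of order at most $l+1$ are $O(z^{-1/4})$. Thus the flow tends to the conical flow with a weak shock past the sharp wedge or cone.}

\bigskip

\emph{Proof}. Take an even $k>l+m/2+4$. Choose $n$ so large that, for small $\eps$, the conclusion of Theorem 6 implies $\nn{u}_k<\eps^{n/2}$. Fix $\nu$. For $u\in\mathcal U$ let $\Phi(u)$ be the solution given by Corollary 4 for the data $JQ(Ju)$ and $JQ_\Gamma(Ju)$.

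The set $J\mathcal U$ is bounded in $\mathcal X_{k+2}$. By (\ref{struct}), the functions $z^{1/8}Q(Ju)$ are bounded in
\[
L^2((0,1);H^{k+1})\cap H^1((0,1);H^k),
\]
and the functions $z^{1/8}Q_\Gamma(Ju)$ are bounded in $H^{k+2}$. By Rellich's Theorem and the growth of $z^{1/8}$, the pairs $(Q(Ju),Q_\Gamma(Ju))$ form a relatively compact subset of $L^2((0,1);H^k)\times H^k$. The outer factor $J$ gains two more derivatives. Hence $\Phi:\mathcal U\to\mathcal X_k$ is well defined, continuous, and compact, and its values lie in $\mathcal X_{k+1}$.

By Theorem 6 the equation $u=t\Phi(u)$, $0\le t\le1$, has no solution on $\partial\mathcal U$. The Leray--Schauder principle then provides a fixed point $u_\nu\in\mathcal U$. As $\nu\to0$, a subsequence of $u_\nu$ converges weakly to some $u\in\mathcal U$. The functions $Ju_\nu$ have the same weak limit, and they converge locally uniformly together with their first derivatives. We can therefore pass to the limit in (\ref{reg}), and $u$ solves (\ref{nonlin}).

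Solving the equation for $u_{\eta\eta}$ and differentiating repeatedly in $\eta$, we obtain
\[
\sup_\eta|\partial_\eta^iu(\cdot,\eta)|_{k-i}\preceq\eps^{n/2},\qquad i\le l+2.
\]
For large $n$ it follows that $u=O(\eps^2)$ in $C_b^{l+1}$. Define $h$ by (\ref{ansatz}). Then $h$ and $h+\eta h_\eta$ have positive lower bounds, so (\ref{hod}) maps $\Omega$ diffeomorphically onto a layer of positive thickness. Extend $\phi$ by $e\cdot x$ outside the layer. Then (\ref{weak}) holds, by (\ref{W}) and (\ref{layer}). The normal to the shock is $N+O(\eps)$ and $e\cdot N=-\sigma$, so the stream enters the layer. In doing so its density rises from $\eps$ to $\rho_0+o(1)$, which is the entropy condition.

The expansions in \emph{i)}, and assertion \emph{iii)}, follow from (\ref{ansatz}) and Proposition 2. The conical shock makes an angle $O(\eps)$ with the body, so it is the weak one. At the nose (\ref{h0}) gives $\rho_0zh_0\tr S=1$, whence the formula for the distance $\eps zh(y_0,1)$.

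For \emph{ii)}, note that in $C_b^l(\Omega)$
\[
|\nabla\phi|^2-c^2=\frac{\gamma+1}2(q^2-q_*^2)+o(1).
\]
If $\kappa<\kappa_*$, the right side is negative. Let $\kappa>\kappa_*$. Every vector of length less than $\kappa$ is a value of $\nabla B$, and by convexity and (B2) a vector of length $\kappa_*$ is attained exactly once. So $\nabla B$ maps $\{q=q_*\}$ diffeomorphically onto a sphere. This level set is regular by (\ref{acc}), and it bounds the relatively compact set $\{q<q_*\}$. The Implicit Function Theorem completes the proof of Corollary 7.

\bigskip

\textbf{Remarks}. \emph{i)} The solution of (\ref{nonlin}) is unique in $\mathcal U$. Indeed, the difference $v$ of two solutions satisfies $Lv=H^{ab}v_{ab}+f$, where $H$ is evaluated at one of them, and $|f|$ and $|L_\Gamma v|$ are pointwise $\preceq\eps^{n/2}|\mathbf v|$. Apply Theorem 5 with $s=0$ and integrate by parts as in (\ref{top}). The result is $\nn{v}_0^2\preceq\eps^{n/2}\nn{v}_0^2$, so $v=0$. We make no claim of uniqueness in the large.

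\medskip

\emph{ii)} The number $M_0$ depends on $\gamma$, $B$, and $l$. The proof does not reach moderate Mach numbers. Nor does it apply to the full Euler equations, for which the compression across a shock stays bounded as $M_\infty\to\infty$ with $\gamma$ fixed, so that the layer does not become thin.

\subsection{Bounded bodies}

The \emph{windward side} of a convex body is the part of its surface on which $\sigma>0$.

\bigskip

\textbf{Corollary 8}. \emph{Let a bounded convex body have a smooth boundary with positive-definite second fundamental form. Let $\Sigma'$ be a compact subset of its windward side containing $\{q\le q_*\}$ in its interior, and let $l\ge2$. For all sufficiently large $M_\infty$ there are a detached shock over $\Sigma'$ and a $C^{l+1}$ solution of (\ref{pot}) in the layer between $\Sigma'$ and the shock. They satisfy the slip, Rankine--Hugoniot, and entropy conditions. The distance from the nose to the shock is as in Corollary 7, and the layer contains a subsonic region bounded by the body, the shock, and a sonic hypersurface, beyond which the flow is supersonic.}

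\bigskip

\emph{Proof}. The windward side is the graph of a function $B$, with positive-definite Hessian, over a bounded convex open set $O$. Place the nose over the origin. Choose a smoothly bounded convex open set $O'$, relatively compact in $O$, which contains the projection of $\Sigma'$. Let $\mathfrak g$ be its Minkowski functional.

For large $C_1$, the function $C_1(\mathfrak g-1)$ is less than $B-1$ near the projection of $\Sigma'$. It exceeds $B+1$ near a level set $\{\mathfrak g=t\}\subset O$ with $t>1$. Take a regularized maximum of the two functions inside that level set, and continue it by $C_1(\mathfrak g-1)$ outside. This gives a smooth convex function on $\mathbb R^m$ with bounded gradient. Take its regularized maximum with $\kappa|x'|-C_2$, where $\kappa$ exceeds both that bound and $\kappa_*$, and $C_2$ is large.

The result $\tilde B$ equals $B$ near the projection of $\Sigma'$, and satisfies (B1) after a translation. If $|\xi|\le\kappa_*$, then the convex function $\tilde B-\xi\cdot x'$ has a nondegenerate minimum in the projection of $\Sigma'$, and so has no other critical point. Thus (B2) holds. Apply Corollary 7 to $\tilde B$ and restrict the solution to the layer over $\Sigma'$. This completes the proof.

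\section{Appendix. Multiplier identities}

We use two standard forms of G\aa rding's inequality on $\Sigma$. Both follow from Plancherel's Theorem by freezing coefficients; \emph{cf.}\ \cite{Z}, Ch.\ 4. The partition of unity can be chosen uniformly because the end is cylindrical.

\medskip

(G1) Let a real quadratic form in the derivatives of $v$ of order at most $k+1$ have coefficients in $C_b^\infty$ and principal symbol at least $C^{-1}|\xi|^{2k+2}$. Then it is bounded below by $C^{-1}|v|_{k+1}^2-C|v|_k^2$.

\medskip

(G2) Let a real quadratic form in $(\hbar\nabla)^iv$, $i\le k$, have coefficients bounded in $C_b^\infty$ uniformly in $\hbar$. Its symbol is obtained by replacing $\hbar\nabla$ by $\sqrt{-1}\,\zeta$, conjugating one factor, taking the real part, and discarding terms $O(\hbar)$. If the symbol is at least $C^{-1}(1+|\zeta|^2)^k$, then for small $\hbar$ the form is bounded below by $C^{-1}|Dv|_0^2$.

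\medskip

We write $\{f_1,f_2\}=\partial_\xi f_1\cdot\partial_yf_2-\partial_yf_1\cdot\partial_\xi f_2$, and $\mathcal L_T$ for the Lie derivative. Put $M_1=X+a$, and let $\theta$ be as in (\ref{bsym}).

\bigskip

\textbf{Proposition 9}. \emph{(a) Let $\mathcal H$ be a bilinear form in $(\mathbf u,\mathbf v)$ whose part pairing $(du,u')$ with $(dv,v')$ is symmetric. Let $Y$ be a first-order operator on $\Sigma$ with real coefficients, and let $v=DYDu$. Then, for fixed $\hbar$,}
\[
\Big|\int_\Omega\mathcal H(\mathbf u,\mathbf v)\Big|\le C\|\mathcal H\|\,\|Y\|\left(\|u\|_{k+1}^2+\|u'\|_k^2\right),
\]
\emph{where $\|\mathcal H\|$ and $\|Y\|$ are $C_b^{2k+4}$-norms of the coefficients.}

\medskip

\emph{(b) The form $\int(DPv)(M_1Dv)$ is of the type in (G1), with principal symbol}
\[
|\hbar\xi|^{2k}\left(aG-\ell wK(T\xi)^2-\tfrac12\mathcal L_TG-k\{\log|\xi|,G\}T\xi\right).
\]

\emph{(c) The form $\int D(\alpha v)(M_1Dv)$ is of the type in (G2), with symbol}
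\[
(1+|\zeta|^2)^k\Big(a\alpha-\tfrac12T\alpha-k\frac{\langle\zeta,d\alpha\rangle T\zeta}{1+|\zeta|^2}\Big).
\]

\emph{(d) For $f\in C_b^\infty$, the commutator $[D,X+f]$ is an operator of order $k$ in $\hbar\nabla$, with uniformly bounded coefficients and symbol $(1+|\zeta|^2)^{k/2}\theta$.}

\bigskip

\emph{Proof}. (a) The operator $\mathcal M=DYD$ is real and of odd order $2k+1$, so $\mathcal M+\mathcal M^*$ has order $2k$. Put $\Xi=(du,u')$. In a local frame, $(dv,v')$ equals $\mathcal M\Xi$ plus an operator of order $2k+1$ applied to $u$. If $\mathcal H_1$ is the symmetric block of $\mathcal H$, then
\[
\int\Xi\cdot\mathcal H_1\mathcal M\Xi=\frac12\int\Xi\cdot(\mathcal H_1\mathcal M+\mathcal M^*\mathcal H_1)\Xi,
\]
and the operator in parentheses has order $2k$. Each remaining term pairs $u$ with $u$ or $\Xi$ through an operator of order at most $2k+1$. Integration by parts on $\Sigma$ distributes the derivatives as required.

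(b) Put $U=Dv$ and $P_0=-\dv_\mu(G\,d\,\cdot)$, so that $DPv=PU+[D,P]v$. As $P_0$ is symmetric and $X$ is skew-symmetric,
\[
\int(P_0U)(XU)=-\frac12\int\big([X,P_0]U\big)U,
\]
and $[X,P_0]$ has principal symbol $\mathcal L_TG$. The products $(P_0U)(aU)$ and $(-\ell wKTU)(XU)$ contribute $aG$ and $-\ell wK(T\xi)^2$. The commutator $[D,P]$ has order $k+1$ and principal symbol
\[
-\sqrt{-1}\,k\,|\hbar\xi|^k\{\log|\xi|,G\}.
\]
Multiplying by the conjugate of the symbol $\sqrt{-1}\,|\hbar\xi|^kT\xi$ of $XD$ gives the last term. All other products have lower order.

(c) We have
\[
\int D(\alpha v)(M_1U)=\int\left(a\alpha-\tfrac12T\alpha\right)U^2+\int\big((a-X)[D,\alpha]v\big)U.
\]
The commutator $[D,\alpha]$ is $\hbar$ times an operator of order $k-1$ in $\hbar\nabla$. So $a[D,\alpha]$ is $O(\hbar)$, and $X[D,\alpha]$ has symbol $k(1+|\zeta|^2)^{k/2-1}\langle\zeta,d\alpha\rangle T\zeta$.

(d) The commutator of $D$ with a function is $O(\hbar)$. The symbol of $[D,T]$ is $\{(1+|\zeta|^2)^{k/2},T\zeta\}$. Since $T$ is the gradient of $\tau$, we have $\{|\zeta|^2,T\zeta\}=2\Hess\tau(\zeta,\zeta)$. This completes the proof.

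\end{document}
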